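\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\an}{{\mathcal O}}
\newcommand{\mer}{{\mathcal M}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\Ii}{{\mathcal I}}
\newcommand{\Jj}{{\mathcal J}}
\newcommand{\Kk}{{\mathcal K}}
\newcommand{\gtp}{{\mathfrak p}}
\newcommand{\gtq}{{\mathfrak q}}
\newcommand{\gtm}{{\mathfrak m}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cl}{\operatorname{Cl}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\trd}{\operatorname{trdeg}}
\newcommand{\Sper}{\operatorname{Sper}}
\newcommand{\veps}{\varepsilon}
\newcommand{\ol}{\overline}

\begin{document}

\title[The Br\"ocker--Scheiderer theorem for global analytic functions]{The Br\"ocker--Scheiderer theorem\\ for global analytic functions}
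\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\R^n$ be a (global) real analytic set of dimension $m\geq1$, not necessarily compact or coherent. Then every finite system of strict analytic inequalities on $X$ is equivalent to one with $m$ inequalities, and every finite system of non-strict inequalities to one with $m(m+1)/2$. Both bounds are attained on each $X$. On the way, we obtain in every dimension a Positivstellensatz with positive semidefinite coefficients.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

A celebrated theorem of Br\"ocker and Scheiderer \cite{br,sch} bounds the length of a system of inequalities by the dimension. On a real algebraic set of dimension $m\geq1$, any finite system of strict polynomial inequalities can be replaced by $m$ strict inequalities, and any finite system of non-strict ones by $m(m+1)/2$. Together with Hilbert's 17th Problem and the Positivstellensatz, it is one of the basic results that one would like to have for global analytic functions.

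\subsection{Global semianalytic sets}
Let $X\subset\R^n$ be a \emph{$C$-analytic set}, that is, the zero-set of an analytic function on $\R^n$. Let $\an(X)$ be the ring of restrictions to $X$ of analytic functions on $\R^n$. By Grauert's embedding theorem and Cartan's Theorem B, this setting includes all real analytic manifolds. Given $f_1,\ldots,f_r\in\an(X)$, the subsets
$$
\{f_1>0,\ldots,f_r>0\}\quad\text{and}\quad\{f_1\geq0,\ldots,f_r\geq0\}
$$
of $X$ are called \emph{basic open} and \emph{basic closed}. Their finite Boolean combinations are the \emph{global semianalytic sets}. The \emph{stability index} $s(X)$ (resp. $\ol s(X)$) is the least number of inequalities that suffices for all basic open (resp. closed) sets, or infinity if there is none.

Andradas, Br\"ocker and Ruiz extended the algebraic theory to germs and to compact sets \cite{abr1,abr2}, where excellent rings are available. Without compactness, the stability indices were computed for manifolds of dimension $2$ in \cite{da} and for coherent surfaces in \cite{ad}. We know of no published bound for non-compact sets of dimension $\geq3$, not even for $\R^3$.

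The ring $\an(X)$ is then not noetherian and has orderings `at infinity'. On a surface the troublesome points of a function form a discrete set, and they can be treated independently of each other. In higher dimension, infinitely many singularities of growing complexity may lie on one irreducible set of singular points. We refer the reader to \cite{abf2,abs} for the general background.

\subsection{Positive semidefinite functions}
The literature on positivity has the same two restrictions. Hilbert's 17th Problem was solved under compactness assumptions by Ruiz \cite{rz} and Jaworski \cite{jw}, and Benoist \cite{b1} bounded the number of squares in that case. Fernando \cite{fe} solved it for all $C$-analytic surfaces with $10$ squares, and Benoist \cite{b2} showed that $3$ are enough on normal surfaces.

A Positivstellensatz for strictly positive functions holds in every dimension \cite{aab}. For non-negative functions, Acquistapace, Broglia and Fernando \cite{abf1} proposed versions whose coefficients are infinite sums of squares or positive semidefinite functions. They treated curves, normal surfaces and coherent sets with compact connected components. As pointed out in \cite{fe}, non-normal points are an obstacle already for coherent surfaces.

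\subsection{Main result}
We remove all restrictions on dimension, compactness and singularities.

\begin{thm}[Br\"ocker--Scheiderer theorem]\label{main}
Let $X\subset\R^n$ be a $C$-analytic set of dimension $m\geq1$. Then
$$
s(X)=m\qquad\text{and}\qquad\ol s(X)=\frac{m(m+1)}2.
$$
In addition, there exists an integer $t(m)$, which depends only on $m$, such that each global semianalytic subset of $X$ is a union of at most $t(m)$ sets $\{f=0,g_1>0,\ldots,g_m>0\}$ with $f,g_j\in\an(X)$.
\end{thm}

The core of the proof is a substitute for Abhyankar's inequality. If $V\subset\R^n$ is an irreducible $C$-analytic set, let $\mer(V)$ be the field of fractions of $\an(V)$. We call an ordering of $\mer(V)$ \emph{admissible} if all positive semidefinite analytic functions on $\R^n$ are non-negative in it. Such an ordering need not be centered at a point of $V$.

\begin{thm}[Real valuations]\label{val}
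Let $V$ be an irreducible $C$-analytic set of dimension $m$. Let $v$ be a valuation of $\mer(V)$ compatible with an admissible ordering, with value group $\Gamma$ and residue field $k$. Then $\dim_{{\mathbb F}_2}(\Gamma/2\Gamma)\leq m$. If equality holds, no algebraic extension of $k$ has two different orderings.
\end{thm}

A valuation that violates Theorem \ref{val} yields a fan of $2^{m+1}$ orderings on a finite cover of $V$, all of them over a single ordering $\alpha$. We attach to $\alpha$ a $C$-analytic set $W\subsetneq V$ of minimal dimension. At the generic point of each irreducible component of $W$, the induction hypothesis provides an identity that forbids such a fan. These identities involve unbounded exponents, but always the same number of terms, so they can be glued. The minimality of $W$ then forces $\alpha$ into the region where the glued inequalities hold.

\subsection{Positivstellensatz}
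To pass between points and admissible orderings we need a Positivstellensatz. For $\nu\in\{0,1\}^r$ write $f^\nu:=f_1^{\nu_1}\cdots f_r^{\nu_r}$.

\begin{thm}[Positivstellensatz]\label{pos}
Let $X$ be a $C$-analytic set and $f_1,\ldots,f_r,g\in\an(X)$. Then $g\geq0$ on $\{f_1\geq0,\ldots,f_r\geq0\}$ if and only if there exist $h\in\an(X)$ and positive semidefinite $s_\nu\in\an(X)$ such that
$$
h^2g=\sum_{\nu\in\{0,1\}^r}s_\nu f^\nu\qquad\text{and}\qquad\{h=0\}\subset\{g=0\}.
$$
\end{thm}

The denominator $h$ has no extra zeros at the non-normal points of $X$. We do not claim that the $s_\nu$ are sums of squares, and no global case of Hilbert's 17th Problem is used in this work.

\subsection*{Structure of the article}
Section \ref{s2} contains two analytic tools (Lemmas \ref{glue} and \ref{loj}) and the real algebra that we need. We prove Theorem \ref{pos} in Section \ref{s3}, Theorem \ref{val} in Section \ref{s4} and Theorem \ref{main} in Section \ref{s5}.

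\section{Preliminaries}\label{s2}

\subsection{General terminology}\label{term}
Write $\an:=\an(\R^n)$ and let $\Pp\subset\an$ be the set of positive semidefinite functions. Denote the ideal of a $C$-analytic set $W$ with $\Jj(W)\subset\an$. An \emph{equation} of $W$ is a function $\rho\in\Pp$ such that $\{\rho=0\}=W$. We set $\dim(\varnothing):=-1$.

We use Whitney's approximation theorem in the following form: \emph{an open subset of $\R^n\times\R^k$ whose fibers over $\R^n$ are non-empty and convex contains the graph of an analytic map}. Indeed, a partition of unity gives a continuous section, which one approximates in the fine topology. In particular, each locally bounded function is bounded above by an analytic one.

\subsection{$C$-analytic sets \cite{c,wb}}
Cartan's Theorems A and B hold on $\R^n$. A coherent sheaf of ideals has a global section that is an equation of its zero-set: take a convergent series of squares of invariant generators on a Stein neighborhood of $\R^n$. Locally finite unions of $C$-analytic sets are $C$-analytic, and the irreducible components of a $C$-analytic set form a locally finite family. A proper $C$-analytic subset of an irreducible one has smaller dimension.

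\subsubsection{Generic points}\label{gen}
Let $V$ be irreducible. A property holds \emph{at generic points of $V$} if it holds on $V\setminus V'$ for some $C$-analytic set $V'\subsetneq V$. It holds \emph{near generic points of $V$} if it holds on a neighborhood of such a $V\setminus V'$ in $\R^n$. All estimates $O(\cdot)$ are local.

Generic points of an irreducible component of $W$ lie on no other component. Taking the union of the exceptional sets of the components, we also obtain: \emph{if $W\neq\varnothing$ and $G\subset\R^n$ has no points near generic points of any component of $W$, then $\cl(G)\cap W$ lies in a $C$-analytic set $W'\subset W$ with $\dim(W')<\dim(W)$}.

\subsubsection{Taylor expansion along an irreducible set}\label{taylor}
Let $V$ be irreducible of codimension $c$, and write $\gtp:=\Jj(V)$ and $K:=\mer(V)$. Pick a regular point $x\in V$ and $u_1,\ldots,u_c\in\gtp$ that generate $\gtp\an_{\R^n,x}$. After reordering the coordinates, $\det(\partial u_k/\partial t_l)(x)\neq0$, where $t_1,\ldots,t_c$ are the last $c$ coordinates. By coherence, both properties hold at generic points of $V$. Near such a point, each point of $\R^n$ can be written uniquely as $w+t$, with $w\in V$ nearby and $t\in\{0\}\times\R^c$ small. Its distance to $V$ is comparable to $|t|$ and to $\max_k|u_k|$.

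Let $\gtm_x:=\Jj(\{x\})$. By \cite[VIII.4.4]{abr2}, $\an_{\gtm_x}$ is a regular local ring with the same completion as $\an_{\R^n,x}$. Hence $\an_\gtp$ is a regular local ring of dimension $c$. Consider the local homomorphism
$$
\an_\gtp\to K[[t]],\quad f\mapsto\widehat f:=\sum_a\tfrac1{a!}(\partial_t^af\bmod\gtp)\,t^a.
$$
It is the identity on residue fields and the $\widehat u_k$ generate the ideal $(t)$. Thus, \emph{it is surjective modulo each power of $(t)$}.

\subsection{Gluing along irreducible components}

\begin{lem}\label{glue}
Let $W$ be a $C$-analytic set with irreducible components $V_i$ and let $\omega_i$ be an equation of $V_i$. Then:
\begin{itemize}
\item[(i)] There exists an equation $\omega$ of $W$ such that $\omega=e_i\omega_i$ for each $i$, where $e_i$ is an equation of $\bigcup_{k\neq i}V_k$.
\item[(ii)] For each family $g_i\in\an$ there exists $g\in\an$ such that $g-e_ig_i\in\omega_i\an$ for each $i$. If all $g_i\in\Pp$, we may take $g\in\Pp$.
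\end{itemize}
\end{lem}
\begin{proof}
The case $W=\R^n$ is trivial, so assume $W\neq\R^n$. Cover $\R^n$ by open sets $U$ such that $I_U:=\{i:\ V_i\cap U\neq\varnothing\}$ is finite.

(i) The functions $\omega_U:=\prod_{i\in I_U}\omega_i$ differ on overlaps by positive units. Taking logarithms and using Theorem B, we find $\omega\in\an$ that on each $U$ equals $\omega_U$ times a positive unit. Define $e_i:=\omega/\omega_i$.

(ii) Outside $V_i$ the function $e_i$ is a multiple of $\omega$. Hence the sums $g_U:=\sum_{i\in I_U}e_ig_i$ agree modulo $\omega$ on overlaps. By Theorem B there exists $g\in\an$ such that $g=g_U+a_U\omega$ on each $U$, with $a_U$ analytic. As $\omega_i$ divides $\omega$ and each $e_k$ with $k\neq i$, the congruences hold. If all $g_i\geq0$, then $g\geq-|a_U|\omega$ on $U$. By \S\ref{term} there exists $C\in\an$ such that $g+C\omega\geq0$, and this function satisfies the same congruences.
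\end{proof}

\subsection{\L ojasiewicz's inequality}
Global inequalities of type (i) below are due to Acquistapace, Broglia and Shiota \cite{abs}. We include a proof because we also need (ii).

\begin{lem}\label{loj}
Let $S\subset\R^n$ be a global semianalytic set, $g\in\an$ and $W$ a $C$-analytic set that contains $\cl(S)\cap\{g=0\}$. Then:
\begin{itemize}
\item[(i)] There exists an equation $h$ of $W$ such that $h\leq|g|$ on $S$.
\item[(ii)] For each irreducible component $V$ of $W$ there exists $M\geq1$ such that $\dist(\cdot,V)^M\leq|g|$ on $S$ near generic points of $V$.
\end{itemize}
\end{lem}
\begin{proof}
The cases $W=\R^n$ and $g=0$ are trivial. Let $f_1,\ldots,f_r\neq0$ be functions whose signs define $S$. Extend them, $g$ and the coherent sheaf $\Ii:=\Jj(W)\an_{\R^n}$ to a connected open neighborhood $\Omega\subset\C^n$ of $\R^n$ that is invariant under conjugation.

Let $\pi:\Omega'\to\Omega$ be the canonical principalization of $gf_1\cdots f_r\Ii$ (see \cite{bm} and \cite[Thm.2.0.3]{w}). It is proper. Locally over $\Omega$ it is a finite composition of blow-ups with smooth centers, which are invariant because the procedure is canonical. Thus, $\pi$ maps the real points of $\Omega'$ onto $\R^n$. Around each real point of $\Omega'$ there are real coordinates $z$ in which each $f_j\circ\pi$ is a monomial times a unit, $g\circ\pi$ is $z^a$ times a unit and $\Ii\an_{\Omega'}=(z^b)$.

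Define the divisor $E:=\sum_D(1+{\rm mult}_D(g\circ\pi))D$, where $D$ runs over the components of the zero-set of $\Ii\an_{\Omega'}$. By Grauert's direct image theorem, $\Kk:=\pi_*\an_{\Omega'}(-E)$ is an invariant coherent sheaf of ideals. It has the same zero-set as $\Ii$. We claim: \emph{each local section $h$ of $\Kk$ satisfies $h=O(|g|)$ on $S$}.

By properness it is enough to check this on a small real cube $Q$ with coordinates $z$ as above. There $h\circ\pi$ is divisible by $\prod_{b_k>0}z_k^{a_k+1}$. If $z^b$ vanishes on $Q\cap\pi^{-1}(S)$, so does $h\circ\pi$. Otherwise pick $z\in Q\cap\pi^{-1}(S)$ with $z^b\neq0$. Suppose $a_k>0$ and $b_k=0$ for some $k$. Multiplying $z_k$ by a number in $(0,1]$ does not change the signs of the $f_j\circ\pi$. In the limit we obtain a point of $\cl(S)\cap\{g=0\}$ outside $W$, which is a contradiction. Hence $a_k>0$ implies $b_k>0$, so $g\circ\pi$ divides $h\circ\pi$ and the claim follows.

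(i) Take a global section of $\Kk$ that is an equation of $W$ and divide it by a large enough positive analytic function.

(ii) Pick $x\in V$. By R\"uckert's Nullstellensatz $\Ii_x^M\subset\Kk_x$ for some $M$. By coherence this inclusion holds at generic points of $V$. There $\Ii$ is generated by the functions $u_k$ of \S\ref{taylor}, so $\dist(\cdot,V)^M=O(|g|)$ on $S$. Increasing $M$ by one removes the constant.
\end{proof}

\subsection{Real algebra}
All rings are $\R$-algebras. We use Tarski's quantifier elimination freely.

\subsubsection{Preorderings}\label{pre}
Let $T$ be a preordering of a ring $A$. If $a\in A$ vanishes at each point of the real spectrum $\Sper(A)$ at which $T$ is non-negative, then $-a^{2k}\in T$ for some $k\geq0$ \cite[\S4.4]{bcr}. In a field, an element that is positive in all orderings containing $T$ belongs to $T$.

For a prime ideal $\gtq$ of $A$, denote with $T_\gtq$ the preordering generated by $T$ in the residue field of $\gtq$. The following local--global principle goes back to Br\"ocker.

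\begin{lem}\label{lg}
Let $a_1,\ldots,a_k\in A$. Suppose that $1\in\sum_iT_\gtq a_i$ for each prime ideal $\gtq$ such that $-1\notin T_\gtq$. Then $1+s_0=\sum_is_ia_i$ for some $s_0,\ldots,s_k\in T$.
\end{lem}
\begin{proof}
Otherwise the quadratic module $T-\sum_iTa_i$ does not contain $-1$. It then lies in a semiordering of $A$, whose support is a prime ideal $\gtq$ and which induces a semiordering of the residue field \cite[\S5.1]{pd}. Thus, $-1\notin T_\gtq-\sum_iT_\gtq a_i$, against the hypothesis.
\end{proof}

\subsubsection{Valuations}\label{abh}
Denote the ring, the value group and the residue field of a valuation $v$ of a field $E$ with $B_v$, $\Gamma_v$ and $Ev$. We say that $v$ is \emph{compatible} with an ordering if $B_v$ is convex. Write $\rk$ for the rational rank and $d_2(\Gamma):=\dim_{{\mathbb F}_2}(\Gamma/2\Gamma)$. If $\Gamma\subset\Gamma'$ are torsion-free abelian groups, then
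\begin{equation}\label{groups}
d_2(\Gamma')\leq d_2(\Gamma)+\rk(\Gamma'/\Gamma).
\end{equation}
Indeed, we may assume that $\Gamma'/\Gamma$ is finitely generated. Then $\Gamma\oplus{\mathbb Z}^{\rk(\Gamma'/\Gamma)}$ has finite index in $\Gamma'$, and by the snake lemma both groups have the same $d_2$.

We need Abhyankar's two inequalities \cite{a}. If $v_0$ is the restriction of $v$ to a subfield $K$, then
$$
\rk(\Gamma_v/\Gamma_{v_0})+\trd(Ev/Kv_0)\leq\trd(E/K).
$$
If $B_v$ dominates a noetherian local domain $D$ with residue field $K$ and $E$ is finite over the field of fractions of $D$, then
$$
\rk(\Gamma_v)+\trd(Ev/K)\leq\dim(D).
$$

\subsubsection{Fans}\label{fans}
View the orderings of $E$ as characters $E^*\to\{\pm1\}$. A (finite) \emph{fan} is a non-empty finite set of orderings that is closed under products of three elements. It is an affine space over ${\mathbb F}_2$, on which the sign of each element of $E^*$ is an affine function. We use the following results; see \cite[\S\S3,12,13]{l} and \cite[Ch.IV]{abr2}.
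\begin{itemize}
\item[(a)] (Baer--Krull) The orderings compatible with $v$ that induce a given ordering of $Ev$ are exactly the characters of $E^*$ that extend the resulting character of $B_v^*$. They form a torsor under ${\rm Hom}(\Gamma_v,\{\pm1\})$.
\item[(b)] (Br\"ocker's trivialization theorem) For each fan $\Phi$ there exists a valuation $v$, compatible with all its elements, such that they induce at most two orderings on $Ev$. By (a), $\#\Phi\leq2^{d_2(\Gamma_v)+1}$, and $\#\Phi\leq2^{d_2(\Gamma_v)}$ if $Ev$ has only one ordering.
\item[(c)] (Br\"ocker's stability theorem) Let $\Sigma_T$ be the set of orderings that contain a proper preordering $T$. Suppose that each fan in $\Sigma_T$ has at most $2^m$ elements, where $m\geq1$. Then each subset $\{g_1>0,\ldots,g_r>0\}$ of $\Sigma_T$ can be written as $\{h_1>0,\ldots,h_m>0\}$ with $h_j\in E^*$. Each finite Boolean combination of such sets is a union of at most $\tau(m)$ of them, where $\tau(m)$ depends only on $m$.
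\end{itemize}
Under the hypothesis of (c), if $r>m$ and $g_1,\ldots,g_r\in E^*$, then
\begin{equation}\label{pure}
1\in\sum_{\nu\neq0}Tg^\nu.
\end{equation}
To see this, set $h:=(h_1,\ldots,h_m,1,\ldots,1)\in(E^*)^r$. The diagonal forms $\langle g^\nu\rangle_{\nu\neq0}$ and $\langle h^\nu\rangle_{\nu\neq0}$ have the same dimension and the same signatures on $\Sigma_T$. Hence they represent the same elements with coefficients in $T$ \cite[\S1]{l}, and the second one represents $1$.

Conversely, a relation like \eqref{pure} saves one inequality. This is the device used by Mah\'e \cite{ma} in the algebraic case (see also \cite[\S6.5]{bcr}).

\begin{lem}\label{red}
Let $\Sigma\subset\Sper(A)$ and $f_1,\ldots,f_r\in A$. Let $u:=\sum_{\nu\neq0}s_\nu f^\nu$, where the $s_\nu\in A$ are strictly positive on $\Sigma$. Then there exist $h_2,\ldots,h_r\in A$ such that, in $\Sigma$,
$$
\{f_1>0,\ldots,f_r>0\}=\{u>0,h_2>0,\ldots,h_r>0\}.
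$$
\end{lem}
\begin{proof}
The case $r=1$ is clear. Write $u=a+f_rb$, where $a$ collects the terms with $\nu_r=0$. By induction $\{f_1>0,\ldots,f_{r-1}>0\}=\{a>0,h_2>0,\ldots,h_{r-1}>0\}$. On this set $b>0$, so we may replace the condition $f_r>0$ by $f_rb>0$. Finally, $a$ and $f_rb$ are both positive if and only if their sum $u$ and their product $h_r:=af_rb$ are.
\end{proof}

\section{Proof of Theorem \ref{pos}}\label{s3}

For $f:=(f_1,\ldots,f_r)\in\an^r$ consider the preordering $\Pp[f]:=\sum_\nu\Pp f^\nu$ and write $\{f\geq0\}:=\bigcap_j\{f_j\geq0\}$.

\begin{thm}\label{cert}
If a $C$-analytic set $W$ contains $\{f\geq0\}$, then $-\theta\in\Pp[f]$ for some equation $\theta$ of $W$.
\end{thm}

\subsection{Transfer between points and orderings}
We prove Theorem \ref{cert} by induction on $\dim(W)$, together with the following Artin--Lang property. Denote the real closure at an ordering $\alpha$ with $R_\alpha$.

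\begin{lem}[Transfer]\label{transfer}
Let $V$ be an irreducible $C$-analytic set and $\varphi$ a first order sentence of ordered fields with parameters in $\an$. Then $\varphi$ holds at generic points of $V$ if and only if it holds in $R_\alpha$ for each admissible ordering $\alpha$ of $\mer(V)$.
\end{lem}
\begin{proof}[Proof, assuming Theorem \ref{cert} when $\dim(W)<\dim(V)$]
The truth of $\varphi$ depends only on the signs of finitely many $a_1,\ldots,a_k\in\an$.

Suppose that $\varphi$ holds at generic points but fails at $\alpha$. We may assume that each $a_j\geq0$ at $\alpha$. Let $a$ be the product of those $a_j$ that do not belong to $\Jj(V)$, let $\rho$ be an equation of $V$ and set $f:=(-\rho,a_1,\ldots,a_k)$. On $\{f\geq0\}\setminus\{a=0\}$ the $a_j$ have the same signs as at $\alpha$, so $\varphi$ fails there. Hence $\{f\geq0\}$ lies in a $C$-analytic set $W\subsetneq V$, and $-\theta\in\Pp[f]$ for an equation $\theta$ of $W$. Thus, $\theta\leq0$ at $\alpha$. This is impossible because $\theta\in\Pp\setminus\Jj(V)$.

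Conversely, suppose that the set of points of $V$ at which $\varphi$ fails lies in no proper $C$-analytic subset of $V$. Choose an ultrafilter on $V$ that contains this set and the complements of all proper $C$-analytic subsets. The sign along the ultrafilter is an admissible ordering at which $\varphi$ fails.
\end{proof}

\subsection{Lowering the dimension of the zero-set}

\begin{proof}[Proof of Theorem \ref{cert}]
If $W=\R^n$, take $\theta:=0$. If $W=\varnothing$, at each point some $f_j$ is negative. By \S\ref{term} there exist strictly positive $s_j\in\an$ such that $\sum_js_jf_j<0$, as in \cite{aab}.

Assume now $\varnothing\neq W\neq\R^n$ and that the statement holds in lower dimension. Then Lemma \ref{transfer} holds for each irreducible component of $W$. We proceed in three steps.

\noindent{\sc Step 1.} \emph{Let $V$ be a component of $W$ with equation $\rho$. There exist $q\in\Pp[f]$ and $N\geq1$ such that $q\leq-\rho^N$ near generic points of $V$.}

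We use the notations of \S\ref{taylor}. The closed set $S_j:=\{f_j=\min_kf_k\}$ meets $\{f_j=0\}$ inside $W$, and $f_j<0$ on $S_j\setminus W$. By Lemma \ref{loj}(ii) there exists an even integer $M$ such that $\min_jf_j(w+t)\leq-|t|^M$ for generic $w\in V$ and small $t\neq0$.

Let $F_j\in\an[t]$ be the Taylor polynomial of order $M$ of $f_j$ with respect to $t$. The sentence
\begin{equation}\label{jet}
\exists\,\veps>0\ \ \forall\,t\quad\big(0<|t|<\veps\ \Longrightarrow\ \min\nolimits_jF_j(t)<-\tfrac12|t|^M\big)
\end{equation}
holds at generic points of $V$. By Lemma \ref{transfer} it holds in $R_\alpha$ for each admissible ordering $\alpha$ of $K$.

Let $T$ be the preordering of $K[[t]]$ generated by the $\widehat f_j$ and the $\widehat s$ with $s\in\Pp$. Let $\beta\in\Sper(K[[t]])$ be a point at which $T$ is non-negative. We claim: \emph{$|t|^2$ vanishes at $\beta$}.

Each element of $1+(t)$ is a square. This has two consequences. First, the restriction $\alpha$ of $\beta$ to $K$ is admissible, because for $s\in\Pp\setminus\gtp$ the series $\widehat s$ is its constant term times the square of a unit. Second, the elements of $(t)$ are infinitesimal at $\beta$ with respect to $K$, hence also with respect to $R_\alpha\subset R_\beta$. As $\widehat f_j-F_j\in(t)^{M+1}$, we obtain $F_j(t)\geq-\frac12|t|^M$ at $\beta$ for each $j$. Fix $\veps\in R_\alpha$ as in \eqref{jet}. The universal statement that it satisfies remains true in $R_\beta$, and $|t|<\veps$ at $\beta$. The claim follows.

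By \S\ref{pre} there is an identity
$$
-|t|^{2k}=\sum_{\nu,l}\widehat s_{\nu l}\,a_{\nu l}^2\,\widehat f^{\,\nu},\qquad s_{\nu l}\in\Pp,\ a_{\nu l}\in K[[t]].
$$
By \S\ref{taylor} there exist $b_{\nu l}\in\an$ and $\lambda\in\an\setminus\gtp$ such that $a_{\nu l}\equiv\widehat b_{\nu l}/\widehat\lambda$ modulo $(t)^{2k+1}$. The function $q:=\sum s_{\nu l}b_{\nu l}^2f^\nu\in\Pp[f]$ satisfies
$$
q(w+t)=-\lambda(w)^2|t|^{2k}+O(|t|^{2k+1})
$$
locally uniformly in $w\in V$. As $\rho(w+t)=O(|t|)$, we may take $N:=2k+1$.

\noindent{\sc Step 2.} \emph{There exist equations $\omega$ of $W$ and $h$ of a $C$-analytic set $W'\subset W$ of smaller dimension such that $\omega(\omega-h)\in\Pp[f]$.}

For each component $V_i$ take $\rho_i,q_i,N_i$ as in {\sc Step 1}. Apply Lemma \ref{glue}, with $\omega_i:=\rho_i^{N_i+1}$, to each of the $2^r$ coefficients of the $q_i$. We obtain $q\in\Pp[f]$ such that $q-e_iq_i\in\omega_i\an$ for each $i$. Near generic points of $V_i$ we have $e_i>0$, so
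$$
q+\omega\leq-e_i\rho_i^{N_i}+O(\rho_i^{N_i+1})\leq0.
$$
By \S\ref{gen} the closure of $G:=\{q+\omega>0\}$ meets $W$ inside a $C$-analytic set $W'\subset W$ of smaller dimension. By Lemma \ref{loj}(i) there exists an equation $h_0$ of $W'$ such that $h_0\leq\omega^2$ on $G$. Define $h:=h_0/(1+(q+\omega)^2)$. Then $h(q+\omega)\leq\omega^2$ on all of $\R^n$, so
$$
\omega(\omega-h)=\big(\omega^2-h(q+\omega)\big)+hq\in\Pp[f].
$$

\noindent{\sc Step 3.} \emph{Conclusion.} The set $\{f\geq0,\ \omega-h\geq0\}$ lies in $W\cap\{h=0\}=W'$. By induction there exist an equation $\theta'$ of $W'$ and $p_0,p_1\in\Pp[f]$ such that $-\theta'=p_0+p_1(\omega-h)$. Multiplying by $\omega$, we obtain $-\omega\theta'\in\Pp[f]$. As $\omega\theta'$ is an equation of $W$, this completes the induction and proves Lemma \ref{transfer} as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
The `if' part is clear. For the converse, extend all functions to $\R^n$ and append to $f$ the opposite of an equation of $X$. We may thus assume $X=\R^n$, and also $g\neq0$. Theorem \ref{cert} applied to $(f,-g)$ provides an equation $\theta$ of $\{g=0\}$ and $p,q\in\Pp[f]$ such that $pg=\theta+q$.

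Let $T$ be the preordering of $A:=\an[1/(\theta g)]$ generated by $\Pp$. By the previous identity, $g>0$ at each point of $\Sper(A)$ at which $T$ and the $f_j$ are non-negative. Thus, $g^{-1}\in\sum_\nu T_\gtq f^\nu$ for each prime ideal $\gtq$ of $A$. Apply Lemma \ref{lg} to the elements $gf^\nu$ and clear denominators. We obtain
$$
h:=(\theta g)^{2N}+s=gp'\qquad\text{with } s\in\Pp,\ p'\in\Pp[f].
$$
Then $\{h=0\}\subset\{g=0\}$ and $h^2g=hg^2p'\in\Pp[f]$.
\end{proof}

\section{Proof of Theorem \ref{val}}\label{s4}

We argue by induction on $m$. If $m=0$, then $\mer(V)=\R$ and $v$ is trivial, so the statement holds. Throughout this section $V$ is irreducible of dimension $m\geq1$, and Theorem \ref{val} is assumed in lower dimension.

\subsection{Fans centered at a proper irreducible subset}

\begin{lem}\label{local}
Let $V_0\subsetneq V$ be an irreducible $C$-analytic set and $\gtp:=\Jj(V_0)$. Let $D$ be a domain that is a quotient of $\an_\gtp/\Jj(V)\an_\gtp$ and $E$ a finite extension of its field of fractions. Let $\Phi$ be a fan of $E$ in whose orderings the images of $\Pp$ and $1+\gtp\an_\gtp$ are non-negative. Then $\#\Phi\leq2^m$.
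\end{lem}
\begin{proof}
Write $d:=\dim(V_0)$ and $K:=\mer(V_0)$. By \S\ref{taylor} the ideals $\gtp$ and $\Jj(V)$ have heights $n-d$ and $n-m$. Hence $D$ is a noetherian local domain of dimension $\leq m-d$ with residue field $K$.

Let $v$ be a valuation as in \S\ref{fans}(b) and pick $\beta\in\Phi$. Let $w$ be the valuation whose ring is the convex hull of $D$ with respect to $\beta$. If $a$ lies in the maximal ideal of $D$, then $|ab|\leq\frac12$ for each $b\in D$. Thus, $B_w$ dominates $D$, so
\begin{equation}\label{dom}
\rk(\Gamma_w)+\trd(Ew/K)\leq m-d.
\end{equation}
The rings $B_v$ and $B_w$ are both convex for $\beta$, so one contains the other.

If $B_w\subsetneq B_v$, then $\Gamma_v$ is a proper quotient of $\Gamma_w$. Hence $d_2(\Gamma_v)\leq\rk(\Gamma_v)\leq m-1$ and $\#\Phi\leq2^m$.

If $B_v\subset B_w$, then $v$ induces a valuation $\ol v$ of $Ew$ with residue field $Ev$, and $\Gamma_v/\Gamma_{\ol v}=\Gamma_w$. Its restriction $v_0$ to $K$ is compatible with the ordering induced by $\beta$, which is admissible. By \eqref{groups}, \S\ref{abh}, \eqref{dom} and the induction hypothesis,
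\begin{align*}
d_2(\Gamma_v)+\trd(Ev/Kv_0)&\leq d_2(\Gamma_{v_0})+\rk(\Gamma_w)+\rk(\Gamma_{\ol v}/\Gamma_{v_0})+\trd(Ev/Kv_0)\\
&\leq d_2(\Gamma_{v_0})+m-d\leq m.
\end{align*}
If $d_2(\Gamma_v)<m$, we are done. Otherwise $d_2(\Gamma_{v_0})=d$ and $Ev$ is algebraic over $Kv_0$. By induction $Ev$ has only one ordering, so again $\#\Phi\leq2^m$.
\end{proof}

\subsection{Eliminating large fans}

\begin{proof}[Proof of Theorem \ref{val}]
Write $K:=\mer(V)$ and $r:=m+1\geq2$. Let $\alpha$ be an admissible ordering compatible with $v$ and $\ol\alpha$ the ordering that it induces on $k$. Suppose that the statement fails for $v$.

\noindent{\sc Step 1.} \emph{Some finite extension $L$ of $K$ has a fan $\Phi$ of $2^r$ orderings, all of which extend $\alpha$.}

We first choose an integer $b$, a finite extension $k'$ of $k$ and orderings $\ol\alpha_1,\ol\alpha_2$ of $k'$ that extend $\ol\alpha$. If $d_2(\Gamma)>m$, take $b:=m+1$, $k':=k$ and $\ol\alpha_1=\ol\alpha_2:=\ol\alpha$. Otherwise $d_2(\Gamma)=m$ and some finite extension of $k$ has two orderings. In this case we take $b:=m$ and arrange $\ol\alpha_1\neq\ol\alpha_2$ as follows. If $k$ has only one ordering, use that finite extension. If not, some $a\in k$ is positive for $\ol\alpha$ and is not a square, and we use $k':=k(\sqrt a)$.

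Lift the minimal polynomial of a primitive element of $k'$ to a monic polynomial over $B_v$. It defines an extension $L_0$ of $K$ to which $v$ extends with value group $\Gamma$ and residue field $k'$. By \S\ref{fans}(a) there is exactly one ordering $\alpha_i$ of $L_0$ that is compatible with $v$, extends $\alpha$ and induces $\ol\alpha_i$.

Choose $a_1,\ldots,a_b\in K$, positive for $\alpha$, whose values are independent modulo $2\Gamma$. The extension $L:=L_0(\sqrt{a_1},\ldots,\sqrt{a_b})$ of $L_0$ is totally ramified of degree $2^b$. Thus, $v$ extends uniquely to $L$, with residue field $k'$. Each $\alpha_i$ has $2^b$ extensions to $L$, and by this uniqueness they are compatible with $v$.

Altogether we obtain a set $\Phi$ of $2^r$ orderings. It consists of all orderings of $L$ that are compatible with $v$, extend $\alpha$ and induce $\ol\alpha_1$ or $\ol\alpha_2$. By \S\ref{fans}(a) it is closed under products of three elements, so it is a fan.

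\noindent{\sc Step 2.} \emph{Choice of a $C$-analytic set $W$.}

Write $L=K[y]/(P)$, where $P\in\an[y]$ is monic. The orderings of $L$ over $\alpha$ correspond to the roots of $P$ in $R_\alpha$. Choose $g_1,\ldots,g_r\in\an[y]$, non-zero in $L$, whose signs are affine coordinates on $\Phi$. Then exactly one element of $\Phi$ makes all the $g_j$ positive. The resultant $\delta\in\an$ of $P$ and $g_1\cdots g_r$ does not belong to $\Jj(V)$.

Among all $\theta\in\Pp$ such that
\begin{equation}\label{min}
\{\theta=0\}\subset V\qquad\text{and}\qquad\theta\leq\delta^2\ \text{ at }\alpha,
\end{equation}
choose one for which $W:=\{\theta=0\}$ has minimal dimension. The sum of $\delta^2$ and an equation of $V$ satisfies \eqref{min}, so $\dim(W)<m$. In particular $\theta\notin\Jj(V)$, so $\theta>0$ at $\alpha$.

Given $s_\nu\in\an[y]$ for $\nu\in\{0,1\}^r\setminus\{0\}$, write $u:=\sum_{\nu\neq0}s_\nu g^\nu$. Call $x\in V$ \emph{good} if $u$ and all the $s_\nu$ are strictly positive at $(x,y)$ for each real root $y$ of $P(x,\cdot)$. By quantifier elimination the set
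$$
G:=\{x\in V:\ 0<\theta(x)\leq\delta(x)^2\text{ and $x$ is not good}\}
$$
is global semianalytic. As $P$ is monic, the projection of $Y:=\{(x,y)\in V\times\R:\ P(x,y)=0\}$ to $V$ is proper.

\noindent{\sc Step 3.} \emph{If $W=\varnothing$, we may choose the $s_\nu$ so that $G=\varnothing$.}

Let $x$ belong to the closed set $V\cap\{\theta\leq\delta^2\}$. Then $\delta(x)\neq0$, so at each real root of $P(x,\cdot)$ one of $g_1$, $g_2$, $g_1g_2$ is positive. At that root, assign the value $1$ to the corresponding $s_\nu$ and small positive values to the others. By interpolation we find $s_\nu\in\R[y]$ of degree $<\deg(P)$ for which $x$ is good.

Being good is a convex condition on the coefficients of the $s_\nu$. By properness it is open with respect to $x$ and these coefficients. We impose no condition outside $V\cap\{\theta\leq\delta^2\}$, and \S\ref{term} provides analytic coefficients.

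\noindent{\sc Step 4.} \emph{If $W\neq\varnothing$, we may choose the $s_\nu$ so that $G$ has no points near generic points of any irreducible component $W_i$ of $W$.}

Fix $i$, write $\gtp:=\Jj(W_i)$ and consider the ring
$$
A:=\big(\an_\gtp[y]/(\Jj(V),P)\big)[1/\delta],
$$
in which the $g_j$ are units. Let $T$ be the preordering of $A$ generated by $\Pp$ and $1+\gtp\an_\gtp$. By Lemma \ref{local} and \eqref{pure}, $1\in\sum_{\nu\neq0}T_\gtq g^\nu$ for each prime ideal $\gtq$ such that $T_\gtq$ is proper. Apply Lemma \ref{lg} and clear denominators with a square. We obtain an identity
\begin{equation}\label{id}
\lambda_i^2\delta^{2N_i}+a_{i0}=\sum_{\nu\neq0}a_{i\nu}g^\nu\quad\text{on $Y$},
\end{equation}
where $\lambda_i\in\an\setminus\gtp$ and the $a_{i\nu}\in\an[y]$ have degree $<\deg(P)$. Each element of $1+\gtp\an_\gtp$ is positive near generic points of $W_i$. Hence all the $a_{i\nu}$, including $a_{i0}$, are non-negative at the points of $Y$ that lie above a neighborhood of the generic points of $W_i$.

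By Lemma \ref{loj}(ii) applied to $\theta$ on $\R^n$, a high power $\omega_i$ of an equation of $W_i$ satisfies $\omega_i\leq\theta^{N_i+2}$ near generic points of $W_i$. The degrees of the $a_{i\nu}$ are bounded independently of $i$, so we can apply Lemma \ref{glue} to the coefficients of each power of $y$. We find $s_\nu\in\an[y]$ such that
$$
s_\nu-e_i(a_{i\nu}+\theta^{N_i+1})\in\omega_i\an[y]\quad\text{for each $i$ and each $\nu\neq0$.}
$$
Let $(x,y)\in Y$, with $x$ close to a generic point of $W_i$ and $0<\theta(x)\leq\delta(x)^2$. As $y$ stays bounded, \eqref{id} gives
$$
s_\nu\geq e_i\theta^{N_i+1}-O(\theta^{N_i+2})\qquad\text{and}\qquad u\geq e_i\lambda_i^2\theta^{N_i}-O(\theta^{N_i+1}).
$$
At generic points of $W_i$ we have $e_i\lambda_i^2>0$ and $\theta=0$. Thus, $x$ is good if it is close enough to such a point.

\noindent{\sc Step 5.} \emph{Conclusion.}

We claim: \emph{$u$ and all the $s_\nu$ are strictly positive on $\Phi$}. If $W=\varnothing$, each $x\in V$ with $0<\theta\leq\delta^2$ is good, and the claim follows from Lemma \ref{transfer}.

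Assume $W\neq\varnothing$. By {\sc Step 4}, \S\ref{gen} and Lemma \ref{loj}(i), there exists an equation $h$ of a $C$-analytic set $W'\subset W$ of smaller dimension such that $h\leq\theta$ on $G$. Thus, at each $x\in V$,
$$
0<\theta\leq\delta^2\ \text{ and }\ \theta<h\quad\Longrightarrow\quad x\text{ is good}.
$$
By Lemma \ref{transfer} this implication holds in $R_\alpha$. By the minimality of $\dim(W)$, the function $h$ does not satisfy \eqref{min}. Hence $0<\theta\leq\delta^2<h$ at $\alpha$, and the claim follows.

By Lemma \ref{red}, the singleton $\Phi\cap\{g_1>0,\ldots,g_r>0\}$ is defined in $\Phi$ by $r-1$ strict inequalities. However, $r-1$ affine equations cannot single out a point of an affine space of dimension $r$. This contradiction finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

In \S\S\ref{open}--\ref{boole} we only assume $\dim(X)\leq m$, where $m\geq1$. Let $V\subset X$ be irreducible. The admissible orderings of $\mer(V)$ are those that contain the proper preordering
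$$
T_V:=\{s/\lambda^2:\ s\in\Pp,\ \lambda\in\an\setminus\Jj(V)\}.
$$
By Theorem \ref{val} and \S\ref{fans}(b), each fan of admissible orderings has at most $2^m$ elements. Thus, \S\ref{fans}(c) and \eqref{pure} apply to $T_V$. To pass from these generic statements to exact ones we follow the algebraic pattern of \cite{br,ma,sch}, with Lemmas \ref{glue} and \ref{loj} in place of noetherianity.

\subsection{Basic open sets}\label{open}
Let $S:=X\cap\{f_1>0,\ldots,f_r>0\}$, where $f_j\in\an$ and $r>m$. It is enough to describe $S$ with $r-1$ inequalities. Write $F:=f_1\cdots f_r$, $Z:=\{F=0\}$ and $Q:=\sum_{\nu\neq0}\Pp f^\nu$. We claim: \emph{for each $C$-analytic set $Y\subset X$ there exists $u\in Q$ such that $u>0$ on $Y\setminus Z$}.

We use induction on $\dim(Y)$. We may discard the components of $Y$ that lie in $Z$ and assume $Y\neq\varnothing$. By \eqref{pure}, on each component $V_i$ of $Y$ there is an identity $\lambda_i^2=\sum_{\nu\neq0}s_{i\nu}f^\nu$ with $s_{i\nu}\in\Pp$ and $\lambda_i\notin\Jj(V_i)$. Lemma \ref{glue} provides $u_1\in Q$ that equals $e_i\lambda_i^2$ on each $V_i$. Thus, $u_1\geq0$ on $Y$, and $Y':=Y\cap\{u_1=0\}$ has smaller dimension than $Y$.

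By induction there exists $u_2\in Q$ such that $u_2>0$ on $Y'\setminus Z$. The closed set $C:=Y\cap\{u_2\leq0\}$ meets $\{u_1=0\}$ inside $Z$. By Lemma \ref{loj}(i) there exists an equation $h$ of $Z$ such that $h\leq u_1$ on $C$. Define
$$
u:=u_1+\frac{h}{1+u_2^2}\,u_2\in Q.
$$
On $C\setminus Z$ we have $u\geq h/2>0$. On $Y\setminus(C\cup Z)$ the first summand is non-negative and the second one is positive. This proves the claim.

Take $Y:=X$, write $u=\sum_{\nu\neq0}s_\nu f^\nu$ and set $\sigma:=\sum_{\nu\neq0}f^\nu$. Adding $u/(1+\sigma^2)$ to each $s_\nu$ changes $u$ by at most $|u|/2$. Hence we may assume that $u$ and all the $s_\nu$ are strictly positive on $X\setminus Z$. Lemma \ref{red} with $\Sigma:=X\setminus Z$ yields
$$
S=X\cap\{F^2h_2>0,h_3>0,\ldots,h_r>0\}.
$$
Consequently, $s(X)\leq m$.

\subsection{Basic closed sets}
Let $S:=X\cap\{f_1\geq0,\ldots,f_r\geq0\}$. We use induction on $m$. Add to each $f_j$ an equation of the union of the components of $X$ on which $f_j$ is not identically zero. This does not change $S$, and now no $f_j$ vanishes identically on a component of $X$. By \S\ref{open}
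$$
X\cap\{f_1>0,\ldots,f_r>0\}=X\cap\{g_1>0,\ldots,g_m>0\}.
$$
Subtracting equations in the same way, we may assume that no $g_l$ vanishes identically on a component of $X$. Then $Y:=X\cap\{f_1\cdots f_rg_1\cdots g_m=0\}$ has dimension $\leq m-1$. If $\rho$ is an equation of $Y$, we have
\begin{equation}\label{closed}
X\cap\{\rho g_1\geq0,\ldots,\rho g_m\geq0\}=S\cup Y.
\end{equation}

If $m=1$, the set $S\cap Y$ is closed and discrete, hence $C$-analytic. By Lemma \ref{loj}(i) it has an equation $h$ such that $h\leq\rho g_1$ on $S$. Then $S=X\cap\{\rho g_1-h\geq0\}$.

If $m\geq2$, by induction $S\cap Y=Y\cap\{h_1\geq0,\ldots,h_k\geq0\}$, where $k:=m(m-1)/2$. The closed set $S\cap\{h_l\leq0\}$ meets $\{\rho=0\}$ inside $Y\cap\{h_l=0\}$. By Lemma \ref{loj}(i) the latter set has an equation $\eta_l$ such that $\eta_l\leq\rho$ on $S\cap\{h_l\leq0\}$. The function
$$
h_l':=\rho+\frac{\eta_lh_l}{1+h_l^2}
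$$
is non-negative on $S$ and has the same sign as $h_l$ on $Y$. The $k$ inequalities $h_l'\geq0$ and the $m$ inequalities in \eqref{closed} describe $S$. Consequently, $\ol s(X)\leq m(m+1)/2$.

\subsection{Arbitrary global semianalytic sets}\label{boole}
Let $S\subset X$ be global semianalytic and $Y\subset X$ a non-empty $C$-analytic set with components $V_i$. By \S\ref{fans}(c) and Lemma \ref{transfer}, $S$ agrees at generic points of $V_i$ with a set
$$
\bigcup_{j=1}^{\tau(m)}\{g_{ij1}>0,\ldots,g_{ijm}>0\},\qquad g_{ijl}\in\an.
$$
By Lemma \ref{glue} there exist $g_{jl}\in\an$ that equal $e_ig_{ijl}$ on each $V_i$. They describe $S$ on $Y\setminus Y'$, where $Y'\subset Y$ is $C$-analytic of smaller dimension. If $\rho,\rho'$ are equations of $Y,Y'$, then
$$
S\cap(Y\setminus Y')=\bigcup_{j=1}^{\tau(m)}\{\rho=0,\rho'g_{j1}>0,\ldots,\rho'g_{jm}>0\}.
$$
Start with $Y:=X$ and repeat with $Y'$. The process stops after at most $m+1$ steps, so we may take $t(m):=(m+1)\tau(m)$.

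\subsection{Sharpness of the bounds}
We adapt the algebraic examples of \cite{sch}. Assume $\dim(X)=m$. Near a regular point of dimension $m$, some affine functions $x_1,\ldots,x_m$ form a chart of $X$. After a translation and a rescaling, the chart contains a ball centered at the origin that contains the points
$$
p_k:=(\underbrace{k,\ldots,k}_{k-1},0,\ldots,0),\qquad k=1,\ldots,m.
$$
We work in this ball and denote its subset $\{x_{k+1}=\cdots=x_m=0\}$ with $H_k$.

Consider finitely many non-zero analytic function germs on $H_k$ at $p_k$ and the $2^k$ arcs
$$
p_k+(\veps_1\xi^{w_1},\ldots,\veps_k\xi^{w_k},0,\ldots,0),\qquad\veps\in\{\pm1\}^k,\quad\xi\to0^+.
$$
If $1\leq w_1\ll\cdots\ll w_k$, each germ has along these arcs the sign of its lexicographically least term in $x-p_k$, where the exponent of $x_k$ is compared first. This sign is an affine function of $\veps$ over ${\mathbb F}_2$, so at least $k$ germs are needed to single out one arc. Taking $k=m$ and the open positive orthant at $p_m$, we deduce $s(X)\geq m$.

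Next, let $S$ be the basic closed subset of $X$ defined by
$$
x_k\geq0\quad(1\leq k\leq m),\qquad x_k(x_i-k)\geq0\quad(1\leq i<k\leq m).
$$
Suppose $S=\{g_1\geq0,\ld,g_N\geq0\}$ for some $g_l\in\an(X)$. Near $p_k$, the set $S\cap H_k$ is the union of $H_{k-1}$ and the closed positive orthant at $p_k$, so it contains exactly one of the $2^k$ arcs.

A function $g_l$ that vanishes identically on $H_k$ imposes no condition on the arcs. If $g_l$ does not vanish identically on $H_{k-1}$, its least term at $p_k$ is that of its restriction to $H_{k-1}$. This restriction is non-negative near $p_k$, so $g_l$ is positive along all the arcs. Hence at least $k$ of the $g_l$ vanish identically on $H_{k-1}$ but not on $H_k$. These families are disjoint for different $k$. Thus, $N\geq1+\cdots+m$ and $\ol s(X)\geq m(m+1)/2$, which completes the proof of Theorem \ref{main}.
\qed

\end{document}
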